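\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}[section]
\DeclareMathOperator{\rk}{rk}
\newcommand{\F}{\mathbb F_2}
\newcommand{\PP}{\mathcal P}
\newcommand{\CC}{\mathcal C}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\tr}{^{\mathsf T}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Pivot-minors: a dichotomy for graph isomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the complexity of graph isomorphism on every graph class that is closed under pivot-minors. If the class contains the $1$-subdivision of every complete graph, then the problem is GI-complete. Otherwise it can be solved in polynomial time. This is a common generalization of Ponomarenko's theorem on graphs with an excluded minor and of the polynomial-time isomorphism tests for graphs of bounded rank-width and for circle graphs. It also covers all proper vertex-minor-closed classes. The proof uses no structure theorem for minors or pivot-minors. We refine a partition of the vertices along eigenspaces of bounded dimension, and then flip the dense pairs of classes. We prove that every connected component of the resulting graph has bounded cut-rank, and that only polynomially many sets can arise in this way.
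\end{abstract}

\section{Introduction}

Graph isomorphism can be solved in quasipolynomial time \cite{Bab16}, and a long line of work aims to identify the classes on which it can be solved in polynomial time. For sparse graphs there are very general answers. Luks \cite{Luks} treated graphs of bounded degree, Ponomarenko \cite{Pon} treated every proper minor-closed class, and Grohe and Marx \cite{GM} treated every class excluding a topological minor. Less is known for dense graphs. Two prominent tractable cases are graphs of bounded rank-width \cite{GS,GN} and circle graphs \cite{Hsu,KKZ}.

In structural graph theory, these sparse and dense classes are brought together by the \emph{pivot-minor} relation (see \cite{Oum,KO}). Circle graphs and graphs of rank-width at most $k$ are closed under vertex-minors, and hence under pivot-minors. On bipartite graphs, pivot-minors correspond to minors of binary matroids, and so they also encode graph minors. A theorem about pivot-minors therefore tends to contain both a theorem about vertex-minors and a theorem about minors. This leads to the following question.

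\begin{question}\label{q:main}
On which pivot-minor-closed classes can graph isomorphism be solved in polynomial time?
\end{question}

Unlike for minors, one cannot expect the answer to be ``on all proper classes'': bipartite graphs are closed under pivot-minors, and isomorphism of bipartite graphs is GI-complete. The literature that we know of does not answer Question~\ref{q:main}, even for vertex-minor-closed classes.

\paragraph{Contribution}
We answer the question by showing that there is a single obstruction. Write $H^{(1)}$ for the graph obtained from $H$ by subdividing each edge once.

\begin{theorem}\label{thm:main}
Let $\CC$ be a graph class closed under pivot-minors. If $K_h^{(1)}\in\CC$ for all $h$, then graph isomorphism on $\CC$ is GI-complete. Otherwise it can be solved in polynomial time.
\end{theorem}

\section{Overview}

The first half of Theorem~\ref{thm:main} is immediate. A class as described there contains $H^{(1)}$ for every graph $H$, and two graphs are isomorphic if and only if their $1$-subdivisions are. The paper is devoted to the second half.

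\begin{theorem}[Thm.~\ref{thm:algo}]\label{intro:algo}
For every fixed $h$, isomorphism of graphs with no pivot-minor isomorphic to $K_h^{(1)}$ can be decided in polynomial time.
\end{theorem}

\paragraph{Special cases}
Every $h$-vertex graph is a vertex-minor of $K_h^{(1)}$: locally complement at the subdivision vertices of the desired edges, and delete all subdivision vertices. Since pivot-minors are vertex-minors, Theorem~\ref{intro:algo} applies to every proper vertex-minor-closed class.

It also implies Ponomarenko's theorem. Let $G$ have no $K_h$-minor, where $h\ge4$, and let $G^+$ be $G$ with a universal vertex added. Then $G^{(1)}$ is a fundamental graph of the cycle matroid of $G^+$, while $K_h^{(1)}$ is a fundamental graph of the cycle matroid of $K_{h+1}$. Neither the latter matroid nor its dual is a minor of the former. So $K_h^{(1)}$ is not a pivot-minor of $G^{(1)}$, and we may run our test on the subdivided graphs. More generally, the theorem applies to fundamental graphs of all binary matroids that exclude the cycle matroid of a clique and its dual.

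\paragraph{Closed partitions}
Given a partition of the vertices, \emph{flip} (that is, complement) the adjacency between every pair of classes of density above one half. We call the components of the resulting graph \emph{pieces}. The flip may have large rank, so in general a piece can be attached to the rest of the graph in a complicated way.

We therefore refine the partition until it is \emph{closed}. This means that certain matrices defined on each class have no large eigenvalue, except for the constant vector. A large eigenvalue has bounded multiplicity. By Jordan's theorem, splitting a class along its eigenspace thus introduces only symmetries that Luks's method can handle. Our main structural result is the following.

\begin{theorem}[Thm.~\ref{thm:rank} and Thm.~\ref{thm:pieces}]\label{intro:pieces}
Let $G$ have no pivot-minor isomorphic to $K_h^{(1)}$. Then every piece of every closed partition of $G$ has bounded cut-rank, and only polynomially many sets occur as such pieces.
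\end{theorem}

The isomorphism test is a dynamic program over these sets.

\paragraph{Two obstructions}
Suppose that the flip has large rank on a connected family of classes. Pass to a subfamily on which the rank is large but bounded. If the flipped graph is disconnected there, then closedness gives many components, each meeting the flip in large rank. We call this a \emph{bundle}, and show that it forces $K_h^{(1)}$ as a pivot-minor. If the flipped graph is connected there, then shortest paths between random vertices yield any prescribed induced minor. From a suitable induced minor we again extract a bundle.

\paragraph{Related work}
The plan of computing a closure and showing that what remains lies behind small separations comes from Grohe, Neuen and Wiebking \cite{GNW}, who build on Ponomarenko and on Miller \cite{Mil}. They split small colour classes, and obtain a clique minor from many disjoint connected subgraphs. Bundles are our counterpart of that step. Components of a graph flipped along colour classes were used by Grohe and Neuen \cite{GN} for bounded rank-width. Dahan, Grohe, Neuen and Novotn\'y \cite{DGNN} use majorities between colour classes in graphs of bounded VC-dimension.

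Projecting vertices to eigenspaces of bounded dimension goes back to Babai, Grigoryev and Mount \cite{BGM}. Neuen \cite{Neu} recently used the eigenspace of a largest eigenvalue for tournaments with a forbidden subtournament, and Ra{\ss}mann and Schweitzer \cite{RS} used Haussler's lemma for tournaments of bounded VC-dimension.

Our count of pieces relies on describing a flip by boundedly many vertices when the VC-dimension is bounded. This technique is due to Bonnet et al.\ \cite{BDG} and Toru\'nczyk \cite{Tor}, who uses it to reduce a game played with flips to polynomially many positions. Boja\'nczyk et al.\ \cite{BPP} describe sets of small cut-rank by reachability in directed flips. The first case of Lemma~\ref{lem:geodesics} adapts the argument that bounds the VC-dimension of balls in minor-free graphs \cite{CEV,BT}.

\paragraph{Organization}
Section~\ref{sec:prelim} collects the tools we quote. Section~\ref{sec:tame} treats the two obstructions, and Section~\ref{sec:closed} proves Theorem~\ref{intro:pieces}. Section~\ref{sec:compute} shows how to compute closed partitions, and Section~\ref{sec:algo} gives the isomorphism test. Section~\ref{sec:disc} lists open questions. Statements marked ($\ast$) are proved in the appendix.

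\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Graphs are finite and simple. For a graph $G$ we write $V$ for its vertex set, $n=|V|$, and $A$ for its adjacency matrix. Matrices are over $\F$ unless they are said to be real. We write $M[X,Y]$ for a submatrix, $M[X]=M[X,X]$, $J$ for an all-ones matrix and $e_v$ for a unit vector. The \emph{cut-rank} of $Z\subseteq V$ is $\rk A[Z,V-Z]$.

We apply graph terminology to any symmetric matrix $M$, by ignoring its diagonal. Thus we speak of paths, distances and components of $M$. Two vertex sets \emph{touch} if they intersect or are joined by an edge. A graph $F$ is an \emph{induced minor} of $M$ if there are disjoint connected sets $C_x$, for $x\in V(F)$, such that distinct $C_x,C_y$ touch exactly when $xy\in E(F)$. The \emph{$3$-subdivision} of a graph replaces each edge by a path with four edges.

\subsection{Pivots and Schur complements}
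Let $M$ be a symmetric matrix on $V$, let $M[S]$ be nonsingular, and let $R=V-S$. The \emph{Schur complement} is
\[M/S=M[R]+M[R,S]\,M[S]^{-1}M[S,R].\]
We use three standard properties.
\begin{enumerate}
\item[(S1)] Every $y\in\F^R$ has a unique extension $x\in\F^V$ such that $Mx$ vanishes on $S$. The restriction of $Mx$ to $R$ is $(M/S)y$.
\item[(S2)] $\rk M=|S|+\rk(M/S)$.
\item[(S3)] If the rows indexed by a set $S_0$ form a basis of the row space of $M$, then $M[S_0]$ is nonsingular. We call $S_0$ a \emph{row basis}.
\end{enumerate}
For an adjacency matrix $A$ with $A[S]$ nonsingular, put
\[A*S=\begin{pmatrix}A[S]^{-1}&A[S]^{-1}A[S,R]\\ A[R,S]A[S]^{-1}&A/S\end{pmatrix}.\]
\emph{Pivoting} an edge $uv$ replaces $A$ by $A*\{u,v\}$. A \emph{pivot-minor} is obtained by pivoting edges and deleting vertices. Every $A*S$ is obtained by a sequence of pivots, since a nonempty $S$ contains an edge $uv$, and $A*S=(A*\{u,v\})*(S-\{u,v\})$. In particular, $A/S$ is the adjacency matrix of a pivot-minor.

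The binary matroid represented by $(I\mid C)$ has as a \emph{fundamental graph} the bipartite graph with biadjacency matrix $C$. Every fundamental graph of a minor of this matroid is obtained from it by pivots and vertex deletions \cite{Oum}.

\begin{fact}[Geelen and Whittle \cite{GW}]\label{fact:gw}
For every $N$ there is $c$ such that every simple binary matroid of rank $\rho$ with more than $c\rho$ elements has the cycle matroid of $K_N$ as a minor.
\end{fact}

\subsection{VC-dimension}
A family of sets \emph{shatters} $Y$ if every subset of $Y$ is the intersection of $Y$ with a member of the family. Its \emph{VC-dimension} is the largest size of a shattered set. The VC-dimension of a graph is that of its family of neighbourhoods.

\begin{fact}[\cite{Hau,VC}]\label{fact:vc}
For all $k$ and $\delta>0$ there is $p$ such that the following holds for every family of VC-dimension at most $k$ on a finite nonempty set $X$.
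\begin{enumerate}
\item[(a)] The family can be split into at most $p$ groups, so that any two sets in the same group differ in at most $\delta|X|$ elements.
\item[(b)] There is a nonempty multiset $S$ of at most $p$ elements of $X$ such that $\bigl||F\cap S|/|S|-|F|/|X|\bigr|\le\delta$ for every member $F$.
\end{enumerate}
\end{fact}

\subsection{Permutation groups}
Let $\Gamma_d$ be the class of finite groups whose non-abelian composition factors have order at most $d$. It is closed under subgroups, quotients and extensions. A \emph{$\Gamma_d$-coset} of bijections $\Omega_1\to\Omega_2$ is either empty, or a set $\theta\Delta$ where $\Delta\in\Gamma_d$ is a permutation group on $\Omega_1$. It is given by $\theta$ and generators of $\Delta$.

\begin{fact}[\cite{BCP,Luks}; see \cite{LM}]\label{fact:luks}
Fix $d$. Primitive $\Gamma_d$-groups of degree $b$ have order $b^{O(1)}$. Given a $\Gamma_d$-coset and colourings of $\Omega_1$ and $\Omega_2$, the subcoset of colour-preserving bijections can be computed in polynomial time.
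\end{fact}

Passing to the induced action, we can do the same for colourings of tuples of bounded length. The next statement is due to Miller \cite{Mil}. We include a proof because definitions of $\Gamma_d$ vary, and our groups have large cyclic composition factors.

\begin{lemma}[$\ast$]\label{lem:miller}
Fix $d$. Given a $\Gamma_d$-coset and hypergraphs on $\Omega_1$ and $\Omega_2$, the subcoset of isomorphisms between them can be computed in polynomial time.
\end{lemma}

\begin{fact}[Jordan \cite{Jor}]\label{fact:jordan}
For every $k$ there is $d$ such that every finite subgroup of $\mathrm{GL}_k(\mathbb R)$ has an abelian normal subgroup of index at most $d$. In particular, it belongs to $\Gamma_d$.
\end{fact}

\section{Graphs excluding a subdivided clique}\label{sec:tame}

From now on $h\ge3$ is fixed, and all constants may depend on it. Call a graph \emph{tame} if it has no pivot-minor isomorphic to $K_h^{(1)}$. Pivot-minors of tame graphs are tame. This section proves two results about perturbations of small rank. The first one excludes bundles. It is important that $m$ does not depend on $r$.

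\begin{theorem}\label{thm:bundle}
There is $m\ge2$, and for every $r$ a number $K(r)$, with the following property. Let $G$ be tame and $A=M+P$, where $P$ is symmetric of rank at most $r$. Then fewer than $K(r)$ components $Z$ of $M$ satisfy $\rk P[Z,V]\ge m$.
\end{theorem}

\begin{theorem}\label{thm:minor}
For every $k$ there is a graph $F_k$ without isolated vertices with the following property. Let $G$ be tame and $A=M+P$, where $P$ is symmetric of rank at most $k$. Then $F_k$ is not an induced minor of $M$.
\end{theorem}

\subsection{Basic bounds}
We have two ways of showing that a graph is not tame. It may have a pivot-minor with too many distinct rows for its rank, or it may have too many pivot-minors on one vertex set.

\begin{lemma}[$\ast$]\label{lem:traces}
There is $c$ such that in a tame graph, for every independent set $I$ and every $S\subseteq V-I$, the vertices of $I$ have at most $c|S|+1$ distinct neighbourhoods in $S$.
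\end{lemma}

\begin{corollary}\label{cor:rows}
If $G$ is tame and $\rk A=\rho$, then $A$ has at most $(c+1)\rho+1$ distinct rows.
\end{corollary}
\begin{proof}
Let $S$ be a row basis. By (S2) we have $A/S=0$, so $V-S$ is independent in $A*S$. There, the neighbourhood of $v\notin S$ is $A[S]^{-1}A[S,v]$, and this vector determines the row of $v$ in $A$. Apply Lemma~\ref{lem:traces} to $A*S$.
\end{proof}

\begin{lemma}[$\ast$]\label{lem:vc}
Tame graphs have bounded VC-dimension. The number $a_w$ of tame graphs on a fixed set of $w$ vertices is $2^{o(w^2)}$.
\end{lemma}

\paragraph{Path vectors}
Let $Q=(q_0,\dots,q_l)$ be an induced path in a symmetric matrix $M$. For a vector $\varphi\in\F^Q$, the \emph{equation at $q_j$} is $(M[Q]\varphi)(q_j)=0$. For $j\ge1$ it determines $\varphi(q_{j-1})$ from the later entries. So there is exactly one nonzero vector that satisfies the equations at $q_1,\dots,q_l$. We call it the \emph{path vector} of $Q$. It has $\varphi(q_l)=1$, and does not vanish on two consecutive vertices. Uniqueness gives the following.
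\begin{enumerate}
\item[(P1)] If $\varphi(q_0)=1$, then $M[Q-q_0]$ is nonsingular.
\item[(P2)] If the equation at $q_0$ holds, then $\varphi$ spans the kernel of $M[Q]$, and $\varphi(q_0)=1$. Otherwise $M[Q]$ is nonsingular and $\varphi=M[Q]^{-1}e_{q_0}$.
\end{enumerate}
We call $Q$ \emph{singular} or \emph{nonsingular} according to the two cases of (P2).

\subsection{Bundles}

\begin{proof}[Proof of Theorem~\ref{thm:bundle}]
For a number $w$ put $q=\lceil w(w-1)/4\rceil$. By Lemma~\ref{lem:vc} we may choose $m\ge2$ so that for all $w\ge m$,
\begin{equation}\label{eq:m}
a_w<2^{q-w}\qquad\text{and}\qquad q>4(c+1)w+1.
\end{equation}
Suppose that sufficiently many components $Z$, in terms of $r$, satisfy $\rk P[Z,V]\ge m$. The row space of $P$ has at most $2^{r^2}$ subspaces. So we may keep many components for which $P[Z,V]$ has the same row space, of some dimension $w$ with $m\le w\le r$. Choose a set $T$ of $w$ vertices such that restriction to $T$ maps this space isomorphically onto $\F^T$. Discard the components that meet $T$, and let $Y$ be the union of those that remain.

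For $u\in Y$ define its \emph{label} $\ell(u)=A[T,u]=P[T,u]$. The labels in each remaining component span $\F^T$. The row of $u$ in $P$ is a linear function of $\ell(u)$, and $P$ is symmetric. Hence there is a $T\times T$ matrix $b$ such that
\begin{equation}\label{eq:form}
A[Y]=M[Y]+L\tr bL,\qquad\text{where } L=A[T,Y].
\end{equation}
Write $L_S=A[T,S]$. To an induced path $Q$ in $M[Y]$ with path vector $\varphi$ we assign an \emph{output}. If $Q$ is singular, this is the vector $L_Q\varphi$. Otherwise it is the matrix $L_QM[Q]^{-1}L_Q\tr$.

\begin{claim}\label{cl:outputs}
Each remaining component contains $q$ singular paths with distinct outputs, or $q$ nonsingular paths with linearly independent outputs.
\end{claim}
\begin{proof}
Order the component so that every initial segment is connected. Let $v_1,\dots,v_w$ be the vertices at which the span of the labels increases. For $1\le k<w$, let $Z_k$ be the segment preceding $v_{k+1}$, and let $W_k$ be the $k$-dimensional span of its labels.

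For $u\in Z_k$, take a shortest path $Q$ from $v_{k+1}$ to $u$ inside $Z_k\cup\{v_{k+1}\}$. Its path vector $\varphi$ satisfies
\[L_Q\varphi=\varphi(v_{k+1})\,\ell(v_{k+1})+c_u,\qquad\text{where } c_u=\sum_{y\in Q-v_{k+1}}\varphi(y)\ell(y).\]
The vector $c_u$ is $\ell(u)$ plus a combination of labels of vertices of $Z_k$ that are closer to $v_{k+1}$. So the vectors $c_u$ span $W_k$. Select $k$ of these paths for which the $c_u$ form a basis, and say that they have \emph{level} $k$. In total we select $\binom w2$ paths, so at least $q$ of them are of the same kind.

A singular path of level $k$ has output $\ell(v_{k+1})+c_u$, which lies in the span of $W_k$ and $\ell(v_{k+1})$ but not in $W_k$. These outputs are pairwise distinct.

Now consider a nonempty sum of outputs of selected nonsingular paths, and let $k$ be the largest level involved. Take a vector $\psi$ that is orthogonal to $W_k$ and has $\psi\tr\ell(v_{k+1})=1$. For a path of lower level, $L_Q\tr\psi=0$. For a path of level $k$ we have $L_Q\tr\psi=e_{v_{k+1}}$, so by (P2) its output maps $\psi$ to $L_Q\varphi$. Thus the sum maps $\psi$ to a multiple of $\ell(v_{k+1})$ plus a nonempty sum of vectors $c_u$. This vector is nonzero.
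\end{proof}

The number of possible lists of $q$ outputs is bounded in terms of $r$. So we may assume that $q$ components give the same list. In the $i$th of them, let $Q_i$ be the path that gives the $i$th output. No two of these paths touch in $M$.

\smallskip\noindent\emph{Case 1: the outputs are independent matrices $E_1,\dots,E_q$.}
For $\xi\in\F^q$, let $S$ be the union of the paths $Q_i$ with $\xi_i=1$. Then $M[S]$ is nonsingular, and
\[E:=L_SM[S]^{-1}L_S\tr=\sum_i\xi_iE_i.\]
By \eqref{eq:form} and Sylvester's identity, $\det A[S]=\det(I+bE)$. This is a polynomial in $\xi$ of degree at most $w$, and it is nonzero at $\xi=0$. By the minimum distance of Reed--Muller codes, it is nonzero for at least $2^{q-w}$ values of $\xi$.

For each such value, the identity $A[S]M[S]^{-1}L_S\tr=L_S\tr(I+bE)$ gives
\[(A/S)[T]=A[T]+E',\qquad\text{where }E'=E(I+bE)^{-1}.\]
Since $I+bE'=(I+bE)^{-1}$, the matrix $E'$ determines $E$, and hence $\xi$. We obtain $2^{q-w}$ distinct tame graphs on $T$, contradicting \eqref{eq:m}.

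\smallskip\noindent\emph{Case 2: the outputs are distinct vectors.}
Let $s_i$ be the first vertex of $Q_i$ and $\varphi_i$ its path vector. Put $R=\{s_1,\dots,s_q\}$, $S=\bigcup_i(Q_i-s_i)$ and $U=T\cup R\cup S$. By (P1) and (P2), $M[S]$ is nonsingular, and the kernel of $M[R\cup S]$ has basis $\varphi_1,\dots,\varphi_q$. By \eqref{eq:form},
\[\rk A[U]\le|S|+3w\qquad\text{and}\qquad\rk A[S]\ge|S|-w.\]
Let $S_0$ be a row basis of $A[S]$. Then $A[U]/S_0$ is the adjacency matrix of a tame graph, and has rank at most $4w$.

Suppose that its columns $s_i$ and $s_j$ are equal, with $i\ne j$. By (S1), $A[U]x=0$ for some $x$ supported on $S_0\cup\{s_i,s_j\}$ with $x(s_i)=x(s_j)=1$. The rows in $T$ give $Lx=0$. By \eqref{eq:form}, the other rows then give $M[R\cup S]x=0$. So $x=\varphi_i+\varphi_j$, and $L\varphi_i=L\varphi_j$, which is false. Hence there are at least $q$ distinct columns. This contradicts Corollary~\ref{cor:rows} and \eqref{eq:m}.
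\end{proof}

\subsection{Induced minors}
The following lemma lets us take Schur complements in $M$ instead of $A$.

\begin{lemma}\label{lem:perturb}
Let $A=M+P$ with $P$ symmetric of rank at most $k$, and let $M[S]$ be nonsingular. Then $G$ has a pivot-minor on $V-S$ whose adjacency matrix differs from $M/S$ by a matrix of rank at most $2k$.
\end{lemma}
\begin{proof}
Let $S_0$ be a row basis of $A[S]$, so that $|S-S_0|\le k$. Put $A'=(A/S_0)[V-S]$. For $y\in\F^{V-S}$, let $x$ be its extension such that $Mx$ vanishes on $S$. The conditions $Px=0$ and $x|_{S-S_0}=0$ define a space of vectors $y$ of codimension at most $2k$. On this space $Ax=Mx$, so (S1) gives $A'y=(M/S)y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minor}]
Put $m'=m+2k$ and $K=K(2m'+2k)$, and let $s$ be sufficiently large. Let $H$ consist of $m'$ disjoint paths, called \emph{spines}, each with $s$ inner vertices, and of vertices $z_1,\dots,z_s$. The vertex $z_j$ is adjacent to the $j$th inner vertex of every spine. Let $F_k$ be the $3$-subdivision of $H$, and suppose that it is an induced minor of $M$, with sets $C_x$.

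\begin{claim}\label{cl:clean}
In $M$ there are pairwise disjoint induced paths $Q_1,\dots,Q_{m'}$ and connected sets $Z_1,\dots,Z_s$ with the following properties.
\begin{itemize}
\item No two of the paths touch, and no two of the sets touch.
\item For all $i,j$, exactly one vertex $p_{ij}\in Z_j$ has neighbours in $Q_i$. These neighbours are one inner vertex of $Q_i$, or two consecutive ones.
\item The vertices $p_{ij}$ are distinct.
\end{itemize}
\end{claim}
\begin{proof}
For each edge $e=xy$ of $H$, take a shortest path from $C_x$ to $C_y$ through the sets of the three subdivision vertices of $e$. It has at least three inner vertices. Choose a \emph{terminal} $t_e$ among them that is neither the first nor the last. Let $D_x$ consist of $C_x$ and the portions of these paths from $C_x$ up to and including their terminals. The sets $D_x$ are connected and meet only in terminals. Every edge within their union lies in one of them. Each terminal of $D_x$ has exactly one neighbour in $D_x$.

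Let $x$ be an inner vertex of a spine. Shrink $D_x$ to a minimal connected set containing its three terminals. Take a shortest path in it between the two terminals on the spine. Take also a shortest path, called the \emph{leg}, from the third terminal to a vertex $p$ that has a neighbour on the first path. By minimality these two paths cover $D_x$. The vertex $p$ is not adjacent to the ends of the first path. It does not have two non-consecutive neighbours on that path, as the vertices between them could be removed.

Concatenate the first paths along the $i$th spine to obtain $Q_i$. Let $Z_j$ be the union of $D_{z_j}$ and the $m'$ legs attached to it.
\end{proof}

We now reduce each path $Q_i=(q_0,\dots,q_l)$ to a single vertex. Let $\varphi$ be its path vector, and let $\varphi'$ be the path vector of $Q_i-q_l$, extended by zero. They are linearly independent, and both satisfy the equations at $q_1,\dots,q_{l-1}$. A solution of these equations is determined by any two consecutive entries. So $\varphi$ and $\varphi'$ restrict to a basis of $\F^2$ on any two consecutive vertices. Hence, for every $j$, one of them has sum $1$ over the neighbours of $p_{ij}$ in $Q_i$.

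Choose the vector that works for at least half of the indices $j$, and discard the other indices. Delete $q_l$ if we chose $\varphi'$, and delete $q_0$ if the chosen vector vanishes there. The chosen vector is now the path vector of the remaining path, and equals $1$ at its first vertex $x_i$. Let $S_i$ be the rest of that path. By (P1), $M[S_i]$ is nonsingular.

Do this for every $i$ in turn. Restrict $G$, $M$ and $P$ to the remaining paths and sets, and put $S=\bigcup_iS_i$. By (S1), the neighbours of $x_i$ in $M/S$ are exactly the remaining vertices $p_{ij}$. On $\bigcup_jZ_j$, the matrices $M/S$ and $M$ differ only at pairs of the form $(p_{ij},p_{ij'})$. By Ramsey's theorem we may keep $K$ indices $j$ so that, for each $i$, the entry $(M/S)(p_{ij},p_{ij'})$ has the same value $\beta_i$ for all $j\ne j'$. Delete the other sets $Z_j$.

Let $\pi_i$ be the indicator vector of the remaining vertices $p_{ij}$, and put
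\[P'=\sum_i\bigl(e_{x_i}\pi_i\tr+\pi_ie_{x_i}\tr+\beta_i\pi_i\pi_i\tr\bigr),\qquad M'=M/S+P'.\]
Then $\rk P'\le2m'$. Each of the $K$ sets $Z_j$ is a component of $M'$, and the rows of $P'$ in $Z_j$ have rank at least $m'$. By Lemma~\ref{lem:perturb}, some tame graph has adjacency matrix $M'+(P'+P'')$ with $\rk P''\le2k$. The rows of $P'+P''$ in each $Z_j$ have rank at least $m'-2k=m$. This contradicts Theorem~\ref{thm:bundle}.
\end{proof}

\section{Closed partitions}\label{sec:closed}

Let $\PP$ be a partition of $V$. For classes $X,Y$, put $B(X,Y)=1$ if more than half of the entries of $A[X,Y]$ are ones, and $B(X,Y)=0$ otherwise. We also view $B$ as a symmetric $V\times V$ matrix that is constant on each block. The \emph{flipped matrix} is $M=A+B$, and its components are the \emph{pieces} of $\PP$.

The \emph{class graph} has vertex set $\PP$, with distinct classes $X,Y$ adjacent if $M[X,Y]\ne0$. A \emph{cluster} is the union of the classes in a component of the class graph. Every piece lies in one cluster. A \emph{region} is the union of all classes within some distance of a given class in the class graph, and of at most $2m$ further classes. Here $m$ is the constant from Theorem~\ref{thm:bundle}.

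We define real-valued \emph{tests} on each class $Y$. There are two kinds of vector tests and two kinds of matrix tests.
\begin{enumerate}
\item[(V1)] For a class $X$: the vector $f(v)=|N(v)\cap X|$, where $N(v)$ is the neighbourhood in $G$.
\item[(V2)] For a region $U\supseteq Y$, a class $X\subseteq U$ and $i\ge0$: choose $a,b\in X$ independently and uniformly, and then a uniformly random shortest path from $a$ to $b$ in $M[U]$, if there is one. Let $f(v)$ be the probability that $v$ is the $i$th vertex of this path, counting from $0$.
\item[(M1)] For a class $X$: the matrix $D(u,v)=|N(u)\cap N(v)\cap X|/|X|$.
\item[(M2)] For a region $U\supseteq Y$ and $r\ge0$: the matrix $D_r$ with $D_r(u,v)=1$ if $u$ and $v$ are at distance at most $r$ in $M[U]$, and $D_r(u,v)=0$ otherwise.
\end{enumerate}
Integer parameters larger than $n$ give nothing new. So there are polynomially many tests, and they can be computed in polynomial time.

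\begin{definition}
An eigenvalue of a matrix test on $Y$ is \emph{$t$-large} if its absolute value is at least $|Y|/t$. The partition $\PP$ is \emph{$t$-closed} if every vector test is constant, and every eigenvector of a matrix test with a $t$-large eigenvalue is constant.
\end{definition}

Increasing $t$ makes the condition stronger. The main result of this section is the following.

\begin{theorem}\label{thm:rank}
There is $t$ such that, for every $t$-closed partition of a tame graph, every cluster $C$ satisfies $\rk B[C,V]<m$.
\end{theorem}

\subsection{Sparsity of the flipped matrix}
Let $\PP$ be $t$-closed. By (V1), all rows of $M[X,Y]$ have the same number of ones. So every vertex has a neighbour in $M$ in each class that is adjacent to its own. In particular, \emph{a piece meets every class of its cluster}.

If $D$ is a matrix test on $Y$ whose entries have mean $\gamma$, then in the operator norm
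\begin{equation}\label{eq:quasi}
\|D-\gamma J\|\le2|Y|/t.
\end{equation}
Indeed, if there is no large eigenvalue, then $\gamma|Y|\le\|D\|<|Y|/t$. Otherwise the constant vector is an eigenvector with eigenvalue $\gamma|Y|$, and no eigenvalue on its orthogonal complement is large.

\begin{lemma}\label{lem:sparse}
For every $\eps\in(0,\frac12)$ there is $t$ such that, for every $t$-closed partition of a tame graph and all classes $X,Y$, each row of $M[X,Y]$ has at most $\eps|Y|$ ones. Consequently, a class that has a neighbour in the class graph has size at least $1/\eps$, and a singleton class is a piece.
\end{lemma}
\begin{proof}
Each $x\in X$ has the same number $\rho|Y|$ of neighbours in $Y$. Suppose that $\eps<\rho<1-\eps$, so that $\rho-\rho^2\ge\eps/2$. By Lemma~\ref{lem:vc} and Fact~\ref{fact:vc}(a), there are $p=p(\eps)$ and a set $X'\subseteq X$ of size at least $|X|/p$ whose neighbourhoods in $Y$ pairwise differ in at most $\eps|Y|/4$ vertices. Let $S$ be one of these neighbourhoods, and put $z=\mathbf 1_S-\rho\mathbf 1$. For the test (M1),
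\[z\tr Dz=\frac1{|X|}\sum_{x\in X}\bigl(|N(x)\cap S|-\rho^2|Y|\bigr)^2\ge\frac1p\Bigl(\frac{\eps|Y|}4\Bigr)^2.\]
On the other hand, $z$ is orthogonal to $\mathbf 1$, so \eqref{eq:quasi} gives $z\tr Dz\le2|Y|^2/t$. This is impossible for $t>32p/\eps^2$.
\end{proof}

\subsection{Connected regions}
We show next that a class of a closed partition cannot be connected within a region, unless the region contains every small induced minor.

\begin{lemma}\label{lem:geodesics}
For every graph $F$ without isolated vertices there is $t$ with the following property. Let $\PP$ be a $t$-closed partition of a tame graph, let $U$ be a region, and let $X\subseteq U$ be a class that has a neighbour in the class graph. If $X$ lies in one component of $M[U]$, then $F$ is an induced minor of $M[U]$.
\end{lemma}
\begin{proof}
All paths and distances are taken in $M[U]$. Let $F'$ be the $3$-subdivision of $F$, and $\nu=|V(F')|$. Call two edges of $F'$ \emph{far} if they are disjoint and no edge of $F'$ joins them. We shall find vertices $a_x\in X$ for $x\in V(F')$, and a path $Q_{xy}$ between $a_x$ and $a_y$ for each edge $xy$, such that the paths of far edges do not touch.

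This suffices. For $x\in V(F)$, let $C_x$ be the union of the paths of the edges of $F'$ incident with $x$. These sets are connected, and no two of them touch. For $xy\in E(F)$, the paths of its two middle edges in $F'$ form a connected set that meets $C_x$ and $C_y$. Take the interior of a shortest path from $C_x$ to $C_y$ in this set. It touches $C_x$ and $C_y$, but no other $C_z$ and no other such interior. Thus $F^{(1)}$, and hence $F$, is an induced minor.

Choose $\delta>0$ with $62\delta\,|E(F')|^2<1$. Choose $t$ so that Lemma~\ref{lem:sparse} holds for $\eps=\delta$, and $2\nu^2/t<\delta^{\nu^2}$. Let $\gamma(r)$ be the fraction of pairs in $X\times X$ at distance at most $r$. It reaches $1$ by assumption. Let $r$ be least with $\gamma(r)\ge\delta$. Choose the vertices $a_x$ independently and uniformly in $X$.

\smallskip\noindent\emph{Case 1: $\gamma(r+1)\le1-\delta$.}
Consider the event that $a_x$ and $a_y$ are at distance at most $r$ for every edge $xy$ of $F'$, and at distance at least $r+2$ for every non-edge. Its probability is the expectation of a product of fewer than $\nu^2$ factors, each of the form $D_r(a_x,a_y)$ or $1-D_{r+1}(a_x,a_y)$. Each factor has mean at least $\delta$.

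Replace the factors by their means, one at a time. Once the vertices other than $a_x,a_y$ are fixed, the remaining factors multiply to $f(a_x)g(a_y)$, where $f,g$ take values in $[0,1]$. So by \eqref{eq:quasi}, each replacement changes the expectation by at most $2/t$. Hence the event has positive probability.

Fix an outcome in this event, and take shortest paths for the $Q_{xy}$. If $Q_{xy}$ touches $Q_{x'y'}$, then the distance from $a_x$ to $a_{x'}$ and the distance from $a_y$ to $a_{y'}$ add up to at most $2r+2$. For far edges they add up to at least $2r+4$.

\smallskip\noindent\emph{Case 2: $\gamma(r+1)>1-\delta$.}
Now two random vertices of $X$ are at distance $r$ or $r+1$, except with probability less than $2\delta$. Orient the edges of $F'$ arbitrarily. Independently for each edge $xy$, let $Q_{xy}$ be a uniformly random shortest path from $a_x$ to $a_y$.

Fix disjoint edges $xy$ and $x'y'$. Except with probability $12\delta$, all six distances between $a_x,a_y,a_{x'},a_{y'}$ are $r$ or $r+1$. Suppose that this holds, and that the $i$th vertex of $Q_{xy}$ is equal or adjacent to the $j$th vertex of $Q_{x'y'}$. The triangle inequality, applied to the four distances between an end of one path and an end of the other, gives
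\[r-1\le i+j\le r+3\qquad\text{and}\qquad|i-j|\le2.\]
So $2i$ and $2j$ lie in $[r-3,r+5]$, which leaves at most $25$ pairs $(i,j)$.

For fixed $i$ and $j$, the two vertices in question are independent. By (V2), each of them is uniform in its class, conditionally on existing and on which class that is. These classes lie in the cluster of $X$, so they have size at least $1/\delta$. By Lemma~\ref{lem:sparse}, the two vertices are equal or adjacent with probability at most $2\delta$. Thus the two paths touch with probability at most $62\delta$. A union bound over pairs of edges finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Take $t\ge K(3m)$ large enough for Lemma~\ref{lem:geodesics} with $F=F_{3m}$. Suppose that $\rk B[C,V]\ge m$, and fix a class $X\subseteq C$. Let $l$ be least such that the rows of $B$ in the classes within distance $l$ of $X$ have rank at least $m$. Since $m\ge2$, we have $l\ge1$, so $X$ has a neighbour in the class graph.

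Choose $X_1,\dots,X_m$ among these classes, and classes $Y_1,\dots,Y_m$, so that the matrix $(B(X_i,Y_j))$ is nonsingular. Let $U$ be the region formed by the classes within distance $l-1$ of $X$, together with all $X_i$ and $Y_j$. Then $\rk B[U]\le3m$ and $A[U]=M[U]+B[U]$.

By Theorem~\ref{thm:minor} applied to $G[U]$, the graph $F_{3m}$ is not an induced minor of $M[U]$. By Lemma~\ref{lem:geodesics}, $X$ meets at least two components of $M[U]$. For each such component $Z$, the indicator of $X\cap Z$ is a non-constant eigenvector of the test $D_n$, with eigenvalue $|X\cap Z|$. Hence $|X\cap Z|<|X|/t$, and there are more than $t$ such components.

Each $X_i$ is joined to $X$ by a path of classes contained in $U$. So each of these components $Z$ meets every $X_i$, and $\rk B[Z,U]\ge m$. This contradicts Theorem~\ref{thm:bundle} for $G[U]$.
\end{proof}

\subsection{Counting pieces}
Fix $t$ large enough for Theorem~\ref{thm:rank}, and for Lemma~\ref{lem:sparse} with $\eps=\frac14$. From now on, \emph{closed} means $t$-closed.

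\begin{theorem}\label{thm:pieces}
Let $G$ be tame. Every piece of a closed partition of $G$ has cut-rank less than $m$. Only $n^{O(1)}$ subsets of $V$ occur as pieces of closed partitions of $G$.
\end{theorem}
\begin{proof}
Let $Z$ be a piece in a cluster $C$. Since $A[Z,V-Z]=B[Z,V-Z]$, the first statement follows from Theorem~\ref{thm:rank}.

Let $\rho=\rk B[C,V]<m$. Choose classes $X_1,\dots,X_\rho\subseteq C$ and $Y_1,\dots,Y_\rho$ so that $B_0=(B(X_i,Y_j))$ is nonsingular. Then
\begin{equation}\label{eq:formula}
B(u,v)=\bigl(B(u,Y_j)\bigr)_j\;B_0^{-1}\;\bigl(B(X_i,v)\bigr)_i\qquad\text{for all $u\in C$ and $v\in V$.}
\end{equation}
In each of these $2\rho$ classes $X$, take a multiset $S_X$ of bounded size from Fact~\ref{fact:vc}(b), with $\delta=\frac15$, for the neighbourhoods of all vertices of $G$. A vertex $v$ is adjacent to at most a quarter of $X$ if $B(X,v)=0$, and to at least three quarters otherwise. So $B(X,v)=1$ exactly when $v$ is adjacent to a majority of $S_X$.

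Thus $B_0$ and the multisets determine the right-hand side of \eqref{eq:formula} for all $u,v\in V$. Draw an arc from $u$ to $v\ne u$ if this value differs from $A(u,v)$. The out-neighbours of a vertex of $Z$ are its neighbours in $M$. So $Z$ is the set reachable from any one of its vertices. It is therefore determined by $B_0$ and boundedly many vertices.
\end{proof}

\section{Computing closed partitions}\label{sec:compute}

We now show that a partition can be refined to a closed one while keeping control of the way isomorphisms permute its classes. Tameness is not needed for this.

\begin{theorem}\label{thm:closure}
There is $d$ such that the following tasks can be solved in polynomial time.
\begin{enumerate}
\item[(a)] Given a vertex-coloured graph $H$, compute a closed partition $\PP(H)$ that refines the colour classes. It depends only on the graph and its partition into colour classes, in an isomorphism-invariant way.
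\item[(b)] Given $H_1$ and $H_2$, compute a $\Gamma_d$-coset of bijections $\PP(H_1)\to\PP(H_2)$ that contains every bijection induced by a colour-preserving isomorphism.
\end{enumerate}
\end{theorem}
\begin{proof}
Given a partition, we define \emph{probes} on each class $Y$. A vector test $f$ gives the probe $ff\tr$. A matrix test and one of its large eigenvalues $\lambda$ give as a probe the orthogonal projector onto the eigenspace of $\lambda$. The squared eigenvalues of a matrix test add up to at most $|Y|^2$, so every probe has rank at most $t^2$.

A probe $j$ is thus the Gram matrix of vectors $p_j(v)\in\mathbb R^{t^2}$, for $v\in Y$. Let $\Pi_j$ be the set of these points. Since vector tests are nonnegative, the partition is closed exactly when every $\Pi_j$ is a single point.

The \emph{name} of a probe consists of the bounded tuple of classes that describes its test, the kind of the test, its integer parameters, and $\lambda$ if there is one. Different names count as different probes. The eigenvalue $\lambda$ is an algebraic number, and the projector has entries in $\mathbb Q(\lambda)$. So all probes can be computed exactly in polynomial time.

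For (a), start with the colour classes. In each round, keep two vertices $u,v$ of a class together only if $p_j(u)=p_j(v)$ for every probe $j$ on that class. After $n$ rounds the partition is closed.

For (b), an \emph{isometry} $\Pi_j\to\Pi_{j'}$ is a bijection that preserves inner products. It is determined by the images of at most $t^2$ points, so all isometries can be listed in polynomial time. The isometries of $\Pi_j$ form a finite linear group of dimension at most $t^2$. By Fact~\ref{fact:jordan}, this group lies in $\Gamma_d$ for a constant $d$.

Run the rounds on $H_1$ and $H_2$ in parallel. We maintain a $\Gamma_d$-coset $\Theta$ of bijections between the current partitions $\PP_1,\PP_2$ that contains all those induced by isomorphisms. Initially it consists of the colour-preserving bijection, if there is one. A round has three steps.
\begin{enumerate}
\item Restrict $\Theta$ to the bijections that map names of probes onto names of probes, with corresponding point sets isometric. This amounts to preserving a colouring of tuples of classes of bounded length, so Fact~\ref{fact:luks} applies.
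\item Let $\Omega_i$ be the disjoint union of $\PP_i$ and all sets $\Pi_j$ for $H_i$. Let $\Theta'$ consist of all bijections $\Omega_1\to\Omega_2$ that extend some $\theta\in\Theta$ and map each $\Pi_j$ isometrically onto $\Pi_{\theta(j)}$. The group of $\Theta'$ is an extension of the group of $\Theta$ by a product of isometry groups, so it lies in $\Gamma_d$. It is generated by these isometry groups and arbitrary lifts of the old generators.
\item To a vertex $v$ in a class $Y$ assign the hyperedge $\{Y\}\cup\{p_j(v): j\text{ is a probe on }Y\}$ in $\Omega_i$. The distinct hyperedges correspond to the classes of the refined partition. By Lemma~\ref{lem:miller}, restrict $\Theta'$ to the isomorphisms between the two hypergraphs. The new $\Theta$ is the induced coset on hyperedges.
\end{enumerate}
An isomorphism $H_1\to H_2$ maps each probe to the probe with the corresponding name. It therefore induces an element of $\Theta'$ that preserves the hypergraphs, and the invariant is maintained.
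\end{proof}

\section{The isomorphism test}\label{sec:algo}

\begin{theorem}\label{thm:algo}
Isomorphism of vertex-coloured tame graphs can be decided in polynomial time.
\end{theorem}

Let $G$ be the disjoint union of the two input graphs $G_1,G_2$. It is tame, because pivots act within components and $K_h^{(1)}$ is connected.

The \emph{ports} of a set $Z\subseteq V$ are its classes of vertices with the same neighbours outside $Z$. A set of cut-rank less than $m$ has at most $2^m$ ports. A \emph{labelled set} is a set $Z$ whose ports are numbered $1,2,\dots$, and the \emph{label} of a vertex is the number of its port. Two labelled sets are \emph{equivalent} if their induced subgraphs have an isomorphism that preserves colours and labels. The sets $V(G_1)$ and $V(G_2)$ have one port each, and we have to decide whether they are equivalent.

For a labelled set $Z$ and $v\in Z$, colour each vertex of $G[Z]$ by its input colour, its label, and whether it equals $v$. Let $\PP(Z,v)$ be the closed partition of $G[Z]$ given by Theorem~\ref{thm:closure}. It does not depend on how the ports are numbered. We call its pieces the \emph{children} of $(Z,v)$. If $|Z|\ge2$, they are proper subsets of $Z$, since $\{v\}$ is one of them. Let $\ZZ$ be the smallest family that contains $V(G_1)$ and $V(G_2)$ and is closed under taking children.

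\begin{lemma}\label{lem:family}
The family $\ZZ$ has polynomial size and can be computed in polynomial time. Its members have at most $2^m$ ports each.
\end{lemma}
\begin{proof}
Extend $\PP(Z,v)$ to a partition of $V$ by making every vertex outside $Z$ a singleton class. Each new class is complete or anticomplete to every other class, so its row of the flipped matrix is zero. The pieces inside $Z$ are therefore unchanged.

The extended partition is closed. Tests on singleton classes are trivial. On an old class, a new class $X$ gives a constant vector in (V1) and (V2), and the matrix $0$ or $J$ in (M1). Adding isolated vertices to a region has no effect on the remaining tests.

So every child is a piece of a closed partition of $G$, and Theorem~\ref{thm:pieces} applies. We compute $\ZZ$ by generating children until no new set appears.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algo}]
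We compute equivalence on the labelled members of $\ZZ$, in order of increasing size. Singletons are compared by their colours.

Let $Z$ be a larger labelled member, let $v\in Z$, and let $Z'$ be a child in a cluster $C$ of $\PP(Z,v)$. The child meets every class of $C$, and its adjacency to $Z-Z'$ is given by $B$. So two vertices of $Z'$, in classes $X$ and $X'$, lie in the same port of $Z'$ exactly when
\begin{itemize}
\item $X$ and $X'$ have the same label in $Z$, and
\item $B(X,Y)=B(X',Y)$ for every class $Y\not\subseteq Z'$.
\end{itemize}
This condition is the same for all children in $C$. Indeed, if there are several of them, then no class is contained in any one of them.

A \emph{transversal} of $C$ is a tuple $(X_1,\dots,X_p)$ of classes of $C$, with one class for each port. It labels every child $Z'$ in $C$, by giving the number $j$ to the port that contains $X_j\cap Z'$. The \emph{type} of the transversal is the multiset of equivalence classes of these labelled children. These equivalence classes have already been computed.

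Define a structure $\mathfrak S(Z,v)$ on the set $\PP(Z,v)$. It records the label of each class. For each pair of classes, it records the value of $B$ and whether they lie in the same cluster. It also records which tuples are transversals, and their types. Its arity is at most $2^m$.

\begin{claim}
Let $Z_1,Z_2$ be labelled members of $\ZZ$ of the same size, at least $2$, and fix $v_1\in Z_1$. They are equivalent if and only if, for some $v_2\in Z_2$, the coset of bijections $\PP(Z_1,v_1)\to\PP(Z_2,v_2)$ from Theorem~\ref{thm:closure} contains an isomorphism $\mathfrak S(Z_1,v_1)\to\mathfrak S(Z_2,v_2)$.
\end{claim}
\begin{proof}
Suppose that $\phi$ witnesses equivalence, and put $v_2=\phi(v_1)$. The bijection that $\phi$ induces on classes lies in the coset. It preserves labels, $B$ and clusters. By the description of ports above, $\phi$ maps children to children and their ports to ports. So transversals and their types are preserved as well.

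Conversely, let $\theta$ be an isomorphism of the two structures. It maps clusters to clusters. In each cluster of $Z_1$ fix a transversal. Its image under $\theta$ is a transversal of the same type. So we can match the children in the two clusters, and choose isomorphisms between matched children that preserve colours and the labels given by these transversals. Let $\phi\colon Z_1\to Z_2$ be the union of all these isomorphisms.

Let $u$ lie in the port of a child that is represented by the class $X$ of the fixed transversal. Then $\phi(u)$ lies in the port of the matched child that is represented by $\theta(X)$. The label of $u$ in $Z_1$ is that of $X$, and the label of $\phi(u)$ in $Z_2$ is that of $\theta(X)$. So $\phi$ preserves labels.

Finally, let $u$ and $u'$ lie in different children, in ports represented by $X$ and $X'$. Replacing either vertex by another vertex of its port does not change their adjacency. Hence $A(u,u')=B(X,X')$. In the same way, the adjacency of $\phi(u)$ and $\phi(u')$ is $B(\theta(X),\theta(X'))$, which has the same value. So $\phi$ is an isomorphism.
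\end{proof}

By Fact~\ref{fact:luks}, the condition in the claim can be tested in polynomial time. By Lemma~\ref{lem:family}, there are polynomially many pairs of labelled sets to compare.
\end{proof}

This proves Theorem~\ref{intro:algo}, and with it Theorem~\ref{thm:main}.

\section{Discussion}\label{sec:disc}

\paragraph{Running time}
The exponent of our algorithm depends on $h$, and we have not tried to estimate it. For excluded minors, isomorphism is fixed-parameter tractable \cite{LPPS}.

\begin{question}
Is isomorphism of graphs with no $K_h^{(1)}$ pivot-minor fixed-parameter tractable in $h$?
\end{question}

\paragraph{Avoiding groups}
Graphs with an excluded minor \cite{Gro} and graphs of bounded rank-width \cite{GN} have bounded Weisfeiler--Leman dimension. Our proof does not give this for tame graphs, because splitting along an eigenspace does not name the resulting classes canonically.

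\begin{question}
Do graphs with no $K_h^{(1)}$ pivot-minor have bounded Weisfeiler--Leman dimension?
\end{question}

\paragraph{Matroids}
For bipartite graphs, our test compares binary matroids together with distinguished bases. It does not decide whether the matroids themselves are isomorphic.

\begin{question}
Can isomorphism be decided in polynomial time for represented binary matroids that exclude the cycle matroid of a fixed clique and its dual as minors?
\end{question}

\appendix

\section{Hypergraph isomorphism}

\begin{proof}[Proof of Lemma~\ref{lem:miller}]
Given a coset $\theta\Delta$ and a $\Delta$-invariant set $W\subseteq\Omega_1$, we compute the subcoset that maps the set of traces of hyperedges on $W$ onto the set of traces on $\theta(W)$. The lemma is the case $W=\Omega_1$. For $|W|\le1$ this is a direct check.

Suppose that $W$ is a disjoint union of invariant proper subsets $W_1,\dots,W_b$. Process them in turn, restricting the coset as we go. At step $i$, first recurse on $W_i$. The current coset then acts on pairs consisting of a trace on $W_1\cup\dots\cup W_{i-1}$ and a trace on $W_i$. There are polynomially many such pairs, and the traces on $W_1\cup\dots\cup W_i$ form a subset of them. Use Fact~\ref{fact:luks} to preserve this subset.

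If $\Delta$ is transitive on $W$, choose a system of $b\ge2$ blocks on which it acts primitively. By Fact~\ref{fact:luks}, the kernel of this action has index $b^{O(1)}$. Treat each coset of the kernel as in the previous paragraph, and combine the results. This makes $b^{O(1)}$ recursive calls on sets of size $|W|/b$. Hence the total time is polynomial.
\end{proof}

\section{Neighbourhoods in tame graphs}

\begin{proof}[Proof of Lemma~\ref{lem:traces}]
Choose $N$ so that every $N$-vertex graph has a clique or an independent set of size $2h$. Let $c$ be given by Fact~\ref{fact:gw} for $K_{N+1}$. Suppose that $I$ has more than $c|S|+1$ neighbourhoods in $S$. Then the binary matroid represented by an identity matrix on $S$ followed by $A[S,I]$ has the cycle matroid of $K_{N+1}$ as a minor. The fundamental graph of this minor with respect to a spanning star is $K_N^{(1)}$. So pivots and deletions turn the bipartite graph between $S$ and $I$ into $K_N^{(1)}$, with its $N$ branch vertices on the side of the basis.

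Perform the same operations in $G[S\cup I]$. The edges inside $S$ do not interfere. Indeed, pivoting $xy$ with $x\in S$ and $y\in I$ exchanges the neighbourhoods of $x$ and $y$ among the other vertices, and adds
\[A(u,x)A(y,v)+A(u,y)A(x,v)\]
to every other entry $A(u,v)$. For $u\in I$ the second term vanishes, and for $u,v\in I$ both do. So $I-y+x$ is independent, and the edges between the two sides change exactly as in the bipartite graph.

We obtain a pivot-minor that consists of $K_N^{(1)}$ and some further edges between branch vertices. If $2h$ branch vertices are independent, then $K_h^{(1)}$ is an induced subgraph. Otherwise there is a clique $x_1,\dots,x_h,x_1',\dots,x_h'$ of branch vertices. Keep these, the subdivision vertices $y_i$ of the pairs $x_ix_i'$, and the subdivision vertices $y_{ij}$ of the pairs $x_ix_j$.

Let $S'$ consist of all $x_i'$ and $y_i$. Its adjacency matrix has the form $\left(\begin{smallmatrix}*&I\\ I&0\end{smallmatrix}\right)$, so it is nonsingular. The extension of $e_{x_i}$ in (S1) is the indicator of $\{x_i,x_i',y_i\}$. Hence, in the Schur complement, $x_i$ is adjacent exactly to the vertices $y_{ij}$. The vertices $y_{ij}$ have no neighbours in $S'$, so they remain independent. The Schur complement is therefore $K_h^{(1)}$, a contradiction.
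\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:vc}]
If the VC-dimension is large, then by Ramsey's theorem there is a large shattered set $Y$ that is independent or a clique.

Suppose that $Y$ is independent. We may identify it with $\{0,1\}^r$, where $2^r>cr+1$. Choose vertices $x_1,\dots,x_r$ such that $x_i$ is adjacent to $y\in Y$ exactly when the $i$th coordinate of $y$ is $1$. They lie outside $Y$, and $Y$ has $2^r$ distinct neighbourhoods among them. This contradicts Lemma~\ref{lem:traces}.

Suppose that $Y$ is a clique, and let $k=|V(K_h^{(1)})|$. We may assume that $Y$ consists of vertices $y_0,y_1,\dots,y_k$ and $y_{ij}$, for the pairs $\{i,j\}\subseteq\{1,\dots,k\}$. Choose $x_i$ whose neighbours in $Y$ are $y_i$ and the vertices $y_{ij}$. These vertices lie outside $Y$.

Let $F$ be any set of pairs. Let $S$ consist of the vertices $y_{ij}$ with $ij\in F$, the vertices $y_i$ such that $i$ lies in an odd number of pairs of $F$, and also $y_0$ if that is needed to make $|S|$ even. Then $A[S]=J+I$ is its own inverse, and each $x_i$ has an even number of neighbours in $S$. So passing to $A/S$ changes the adjacency of $x_i$ and $x_j$ exactly when $ij\in F$. Thus every graph on $x_1,\dots,x_k$ is a pivot-minor, a contradiction.

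The bound on $a_w$ is a known consequence of bounded VC-dimension (see \cite{ABBM}), with the following short proof. Fix $\delta\in(0,\frac12)$. By Fact~\ref{fact:vc}(a), every sufficiently large tame graph on $w$ vertices has distinct vertices $u,v$ whose neighbourhoods differ in at most $\delta w$ elements. The graph is determined by $u$, $v$, this difference, and the graph obtained by deleting $u$. So
\[a_w\le w^2\,2^{H(\delta)w}\,a_{w-1},\]
where $H$ is the binary entropy function. Hence $\limsup_w(\log_2a_w)/w^2\le H(\delta)$, and we let $\delta$ tend to $0$.
\end{proof}

\end{document}
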